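\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,geometry,enumerate}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{construction}[equation]{Construction}
\newtheorem{notation}[equation]{Notation}
\newtheorem{assumption}[equation]{Assumption}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
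\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}

\begin{document}

\title[The L\"uroth problem for twisted sectors]{\textbf{Supersingular cusp forms and the L\"uroth problem for the twisted sectors of moduli of curves}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{14H10 14E08 14C25 11F33}

\begin{abstract}
We prove that infinitely many twisted sectors of the moduli stacks of smooth curves are unirational but not stably rational. One of them parametrizes curves of genus $64$ with an automorphism of order $14$. The Artin--Mumford invariant of these examples vanishes, and the minimal degrees of their unirational parametrizations are unbounded. The obstruction is the absence of a universal cycle of codimension $2$. We obtain it from a congruence between modular forms, by raising the level of a cusp form of weight $3$ at a supersingular prime.
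\end{abstract}
\maketitle

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

The Chen--Ruan cohomology \cite{CR} and the stringy Chow ring \cite{AGV} of a smooth Deligne--Mumford stack are assembled from the cohomology and the algebraic cycles of the components of its inertia stack. For $\cM_g$, the components other than $\cM_g$ itself, the \emph{twisted sectors}, are the connected moduli stacks of curves with a non-trivial automorphism. Explicit computations usually start from a rational parametrization of these spaces. We work over $\CC$, and the birational properties of a stack are those of its coarse space.

Pagani \cite{P1} carried out this program in genus $2$. He showed that the rational cohomology of each compactified twisted sector of $\cM_{2,n}$ is generated by divisors. The main case is that of bielliptic curves, whose moduli space he identified with $\overline{M}_{0,5}/S_3$. In higher genus, the hyperelliptic sectors are rational \cite{Bo,Ka}. The bielliptic ones are rational in genus $4$ and $5$ \cite{BD,CD1} and unirational in every genus \cite{CD2}. More general abelian coverings of genus $1$ curves are studied in \cite{P2}. Many twisted sectors are irrational for the simple reason that they are not unirational. Among moduli spaces of abelian surfaces, Gross and Popescu \cite{GP} found one that is unirational and irrational, because it is birational to the Klein cubic.

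In this paper we show that a unirational twisted sector need not even be stably rational, and that the reason can be arithmetic. Let $\cM_{\ell,e,n}$ be the twisted sector of cyclic coverings of degree $\ell e$ of genus $1$ curves with $en$ branch points, all with the same local monodromy, of order $e$ (Definition \ref{sector}). It has dimension $en$, and it lies over $\cM_g$ with $2g-2=\ell e(e-1)n$. Put
$$K_7=\QQ(\sqrt{-7}),\qquad K_8=\QQ(\sqrt{-2}),\qquad K_{12}=\QQ(\sqrt{-3}).$$

\begin{theorem}\label{main}
Let $\ell\in\{7,8,12\}$ and $e\geq2$. Let $p\nmid 2\ell e$ be a prime that is inert in $K_\ell$, and suppose that the $p$-adic valuation of $n$ is $2$ or $3$. Let $X$ be a smooth projective model of $\cM_{\ell,e,n}$.
\begin{enumerate}
\item The variety $X$ is unirational. It is neither stably rational nor retract rational, and every dominant rational map $\PP^{en}\dashrightarrow X$ has degree divisible by $p$.
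\item For some abelian variety $Z$, the product $Z\times X$ carries an integral Hodge class of degree $4$ that is not algebraic.
\item If $\gcd(n,2\ell e)=1$, then $\Br(X)=0$, and $X$ has no universal cycle of codimension $2$.
\end{enumerate}
\end{theorem}

The choice $(\ell,e,n)=(7,2,9)$ gives an $18$-dimensional twisted sector of $\cM_{64}$. The same phenomenon occurs inside the coarse moduli space, in its stratification by automorphism groups.

\begin{corollary}\label{strata}
The unirational twisted sectors of the stacks $\cM_g$ that have trivial unramified Brauer group fall into infinitely many stable birational classes. Moreover, for infinitely many $g$, among them $g=1324$, the locus of curves in $M_g$ with automorphism group $\ZZ/49$ has a component that is unirational and not stably rational.
\end{corollary}

By part (3) of the theorem, these examples are not detected by the invariant of Artin and Mumford \cite{AM}. The first unirational varieties without a universal cycle of codimension $2$ were found by Voisin \cite{V}. They are very general members of a family, and her proof degenerates them to an Artin--Mumford threefold. A twisted sector comes with no parameters to specialize, so we construct the non-algebraic class directly.

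Up to stable birational equivalence, $\cM_{\ell,e,n}$ is the classifying stack of a theta group over the modular curve $Y_1(\ell)$. A cusp form of weight $3$ defines a Brauer class of order $p$ on this stack. The class is ramified, and its residues come from $Y_1(\ell p^2)$. When the form is killed by the Hecke operator $T_p$, these residues are congruent to classes of weight $2$ forms that are supercuspidal at $p$. The congruence produces an integral Hodge class, and supercuspidality prevents this class from being algebraic. Several ingredients have well-known precedents. The use of residues goes back to \cite{AM,CO}, and its link with the integral Hodge conjecture to \cite{CV}. We control cycles of codimension $2$ on a classifying space by Chern classes, as in \cite{T,Pe}. The congruence is an instance of level raising \cite{R2}, at the residue characteristic as in \cite{Kh}, and we prove the version that we need.

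Our method requires a cusp form of weight $3$ on $\Gamma_1(\ell)$. It therefore does not decide the stable rationality of the bielliptic locus itself, or of the twisted sectors of prime order.

\subsection{Summary of the results}

In \underline{Section \ref{sectors}} we write the twisted sectors as quotients of projective bundles over $Y_1(\ell)$. We replace them by a stably birational variety $U$, and we define an invariant $\epsilon$ of certain classes in $H^3(U,\ZZ)$.

In \underline{Section \ref{modular}} we work on modular curves. We construct a Hodge structure $\Lambda$ of weight $1$ and establish its two properties: a congruence (Proposition \ref{raising}) and a vanishing of transfers (Proposition \ref{transfer}).

In \underline{Section \ref{cycles}} we deduce from the second property that $\epsilon$ vanishes on algebraic classes, and from the first that it does not vanish on all Hodge classes. This gives Theorem \ref{general}.

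In \underline{Section \ref{brauer}} we compute the Brauer group, and we prove Theorem \ref{main} and Corollary \ref{strata}.

\section{The twisted sectors}\label{sectors}

\subsection{Cyclic coverings of curves of genus $1$}

\begin{definition}\label{sector}
Let $\ell\geq5$ and $e,n\geq2$. The stack $\cM_{\ell,e,n}$ parametrizes tuples $(C',D,L,\varphi)$, where $C'$ is a smooth curve of genus $1$, $D$ is a reduced effective divisor of degree $en$, $L$ is a line bundle, and $\varphi:L^{\otimes \ell e}\to\cO(\ell D)$ is an isomorphism. We require $\eta:=L^{\otimes e}(-D)$ to have order exactly $\ell$.
\end{definition}

By \cite[Proposition 2.1]{Pa}, such a tuple defines a cyclic covering $C\to C'$ of degree $\ell e$. It is a totally ramified covering of degree $e$ of the \'etale covering defined by $\eta$, so the condition on $\eta$ says that $C$ is connected. In this way $\cM_{\ell,e,n}$ is an open and closed substack of the inertia stack of $\cM_g$. In the notation of \cite{P1}, its datum has $g'=1$, $N=\ell e$, $d_\ell=en$, and $d_i=0$ for $i\neq\ell$.

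\begin{notation}
We write $Y=Y_1(\ell)$ for the affine modular curve of pairs $(E,\eta)$, and $\cE\to Y$ for its universal elliptic curve. A bar denotes the smooth compactification of a curve. We let $V$ be the local system on $Y$ with fibers $H_1(E,\ZZ)$, and we identify it with its dual through the intersection form $\langle\ ,\ \rangle$. We identify $\cE[m]$ with $V/m$.

For $m$ prime to $\ell$, the monodromy group of $V/m$ is $\SL_2(\ZZ/m)$. The monodromy of $V$ at each cusp is conjugate to $\left(\begin{smallmatrix}1&w\\0&1\end{smallmatrix}\right)$ for some $w$ dividing $\ell$.
\end{notation}

\begin{construction}\label{quotient}
Let $\cL$ be a line bundle on $\cE$ of relative degree $d\geq3$, and let $\cW$ be its direct image on $Y$. A finite \'etale subgroup scheme $A\subset\cE[d]$ acts faithfully, by translation, on the bundle of linear systems $\PP(\cW)$. We set
$$M(\cL,A):=\PP(\cW)/A .$$
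This variety is unirational when $\overline{Y}$ has genus $0$, as it does for $\ell=7,8,12$.
\end{construction}

\begin{proposition}\label{coarse}
Let $\cL=\cO(en\cdot 0)\otimes\eta^{-1}$.
\begin{enumerate}
\item The coarse space of $\cM_{\ell,e,n}$ is a dense open subset of $M(\cL,\cE[n])$. In particular $\cM_{\ell,e,n}$ is a twisted sector.
\item If $e=\ell$, the general curve in $\cM_{\ell,e,n}$ has automorphism group $\ZZ/\ell^2$. The image of $\cM_{\ell,e,n}$ in $M_g$ is then birational to $M(\cL,A)$, where $A=\{x\mid nx\in\langle\eta\rangle\}$.
\end{enumerate}
\end{proposition}

\begin{proof}
The pair $(E,\eta)$, with $E=\Pic^0(C')$, is a point of $Y$ and has no automorphisms. We choose an origin of $C'$ such that $L\cong\cO(n\cdot0)$. This identifies $C'$ with $E$, and $D$ with a point of $\PP(\cW)$. The origin is unique up to $E[n]$, which proves (1).

A Fuchsian signature of genus $1$ with at least three periods is finitely maximal \cite{S}. So the automorphism group of the general $C$ is the covering group. Hence, when $e=\ell$, the image in $M_g$ is birational to the quotient of the sector by those $u\in(\ZZ/\ell^2)^*$ that preserve the local monodromy, namely $u=1+s\ell$. Such a $u$ replaces $L$ by $L^{\otimes u}(-sD)=L\otimes\eta^{s}$, and it fixes $D$ and $\eta$. Thus $L$ is only given modulo $\langle\eta\rangle$, and the origin is unique up to $A$.
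\end{proof}

\subsection{A stably birational model}\label{model}

Let $\cG$ be the preimage of $A$ in the theta group of $\cL$. It is a central extension of $A$ by $\mathbb{G}_m$ over $Y$, and it acts linearly on $\cW$. We define
$$U:=\PP(\cW^{\oplus4})^{\circ}/A=(\cW^{\oplus4})^{\circ}/\cG,$$
where $\circ$ denotes the locus on which the group acts freely. Projection to the first summand makes an open subset of $U$ into a vector bundle over an open subset of $M(\cL,A)$. So $U$ is stably birational to $M(\cL,A)$.

Over a disc in $Y$, the group $\cG$ and its representation $\cW$ are constant. Therefore $U\to Y$ is a locally trivial fibration. The complement of $(\cW^{\oplus4})^\circ$ has codimension at least $4$, so a fiber $U_y$ has the cohomology of $B\cG_y$ in degrees at most $4$. In particular
$$H^1(U_y,\QQ/\ZZ)=\Hom(A_y,\QQ/\ZZ),\qquad H^2(U_y,\ZZ)=\Hom(\cG_y,\CC^*).$$
Let $\mathcal{H}^i(R)$ be the local system with fibers $H^i(U_y,R)$. Since $Y$ has the homotopy type of a graph, we have exact sequences
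\begin{equation}\label{leray}
0\to H^1(Y,\mathcal{H}^{i-1}(R))\to H^i(U,R)\to H^0(Y,\mathcal{H}^{i}(R))\to0 .
\end{equation}
We call \emph{vertical} the classes in the subgroup on the left.

\begin{assumption}\label{assumption}
From here to the end of Section \ref{cycles}, we take $\ell\in\{7,8,12\}$ and a prime $p\nmid2\ell$ that is inert in $K_\ell$. We assume that the $p$-adic valuation $k$ of $d$ is $2$ or $3$, and that $A$ contains $\cE[p^k]$.
\end{assumption}

The Sylow $p$-subgroup of $A$ is then $V/p^k$, and the commutator pairing of $\cG$ is perfect on it. Each $v\in V_y/p^k$ has a lift $\tilde v\in\cG_y$ with $\tilde v^{p^k}=1$. This lift is unique up to $\mu_{p^k}$, which lies in the commutator subgroup. As $p$ is odd, a product of two such lifts is again such a lift. So a character $\chi$ of $\cG_y$ gives a character $v\mapsto\chi(\tilde v)$ of $V_y/p^k$. By self-duality, we obtain a map of local systems
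$$r:\mathcal{H}^2(\ZZ)\to V/p^k .$$

\begin{definition}
For a vertical class $s\in H^3(U,\ZZ)$, we let $\epsilon(s)\in H^1(Y,V/p^k)$ be its image under $r$.
\end{definition}

The $A$-torsor $\PP(\cW^{\oplus4})^\circ\to U$, projected to the Sylow $p$-subgroup, has a class $\xi\in H^1(U,V/p^k)$. For $\alpha\in H^1(Y,V/p)$ we put
$$b(\alpha):=\langle\alpha\cup\xi\rangle\in H^2(U,\ZZ/p).$$
Let $\beta:H^2(U,\ZZ/p)\to H^3(U,\ZZ)$ be the Bockstein map.

\begin{lemma}\label{nonzero}
The class $\beta b(\alpha)$ is vertical. If $\alpha\neq0$, then $\epsilon(\beta b(\alpha))$ has order $p$.
\end{lemma}

\begin{proof}
Up to sign, $b(\alpha)$ is the vertical class given by $\alpha\in H^1(Y,\mathcal{H}^1(\ZZ/p))$. The Bockstein map is compatible with \eqref{leray}, and on a fiber it is the inclusion of the characters killed by $p$. So $\pm\epsilon(\beta b(\alpha))$ is the image of $\alpha$ under $p^{k-1}:V/p\to V/p^k$. This map is injective on $H^1$, because $H^0(Y,V/p^{k-1})=0$.
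\end{proof}

\section{The cohomology of modular curves}\label{modular}

\begin{notation}
For $j\geq1$, let $Y_j\to Y$ be the covering that parametrizes vectors $P\in V/p^j$ of order $p^j$. It is the modular curve $Y_1(\ell p^j)$, and $(\ZZ/p^j)^*$ acts freely on it by diamond operators. Let $Y(p)\to Y$ be the covering that parametrizes symplectic bases $(P,Q)$ of $V/p$. It is Galois with group $G=\SL_2(\FF_p)$. We write $\tr$ for the transfer along a finite covering.
\end{notation}

\subsection{The class of weight $3$}

Let $Y_0$ be the curve of $p$-isogenies $\phi:(E,\eta)\to(E',\eta')$, with source and target maps $s,t:Y_0\to Y$. The Hecke operator on $H^1(Y,V)$ and on $H^1(Y,V/p)$ is $T_p=t_*\circ\phi_*\circ s^*$.

\begin{lemma}\label{alpha}
There is a non-zero $\alpha\in H^1(Y,V/p)$ such that $T_p\alpha=0$, and such that $\alpha$ vanishes on a punctured disc around every cusp.
\end{lemma}

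\begin{proof}
In this proof $\eta$ is Dedekind's function. The newforms
$$\eta(z)^3\eta(7z)^3,\qquad \eta(z)^2\eta(2z)\eta(4z)\eta(8z)^2,\qquad \eta(2z)^3\eta(6z)^3$$
have weight $3$ and levels $\ell=7,8,12$, and they have complex multiplication by $K_\ell$. Their $p$-th coefficients vanish, since $p$ is inert.

The Eichler--Shimura isomorphism identifies $T_p$ with the classical Hecke operator, up to a diamond operator. So there are non-zero classes in $H^1(Y,V)\otimes\ZZ_{(p)}$ that are killed by $T_p$ and by restriction to all cusps. The module $H^1(Y,V)\otimes\ZZ_{(p)}$ is torsion free, as $H^0(Y,V/p)=0$. The corresponding modules at the cusps are torsion free, as the widths are prime to $p$. We may therefore choose such a class not divisible by $p$, and we reduce it modulo $p$.
\end{proof}

We fix this $\alpha$, and we put $x:=\langle\alpha,P\rangle\in H^1(Y_1,\FF_p)$.

\begin{lemma}\label{xnonzero}
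The pull-back of $x$ to $Y_2$ is not zero.
\end{lemma}

\begin{proof}
On the kernel of $\pi_1(Y)\to\SL_2(\ZZ/p^2)$, the class $\alpha$ is a homomorphism to $\FF_p^2$ with $G$-stable image. If $x$ vanished on $Y_2$, this image would lie in a line, hence it would be zero. Then $\alpha$ would come from $H^1(\SL_2(\ZZ/p^2),\FF_p^2)$. This group vanishes, because the central element $-1$ acts on $\FF_p^2$ by $-1$.
\end{proof}

\subsection{Raising the level}

Let $\mu_{p+1}\subset\FF_{p^2}^*$ be the non-split torus of $G$. An injective character $\theta$ of $\mu_{p+1}$ defines an irreducible cuspidal representation $\Theta_\theta$ of $G$, of dimension $p-1$. Its character vanishes on regular split elements, and it equals $-\theta(\zeta)-\theta(\zeta^{-1})$ on a regular $\zeta\in\mu_{p+1}$. This set of representations is closed under duality and Galois conjugation.

\begin{definition}
We let $\Lambda$ be the intersection of $H^1(Y(p),\ZZ)$ with the sum of the $\Theta_\theta$-isotypic components of $H^1(Y(p),\CC)$, for $\theta$ injective.
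\end{definition}

The stabilizer in $G$ of a cusp of $Y(p)$ contains a non-trivial unipotent subgroup, and such a subgroup has no invariants in $\Theta_\theta$. Hence $\Lambda$ is contained in $H^1(\overline{Y(p)},\ZZ)$, and it is a Hodge substructure.

\begin{proposition}\label{raising}
There are a morphism $\psi:Y_2\to Y(p)$ and a class $\lambda\in\Lambda\setminus p\Lambda$ such that $\psi^*\lambda\equiv x|_{Y_2}\pmod p$.
\end{proposition}

\begin{proof}
Given $(E,\eta,P)\in Y_1$, let $\phi:E\to E'$ be the quotient by $P$. The lattice of $E'$ is $V'=V+\ZZ\tilde P/p$, where $\tilde P\in V$ lifts $P$. The map $\phi_*:V/p\to V'/p$ has rank one and kills $P$, so
$$\phi_*(v)=\langle v,P\rangle P'$$
for a unique non-zero $P'\in V'/p$. The map $w:(E,\eta,P)\mapsto(E',\eta',P')$ is an automorphism of $Y_1$, and $(aP)'=a^{-1}P'$. Let $y\in H^1(Y_1,\FF_p)$ be the class with $w^*y=x$.

By Shapiro's lemma, $y$ belongs to $H^1(Y,I)$, where $I$ is the local system of $\FF_p$-valued functions on $(V/p)\setminus0$ that are homogeneous of degree $-1$. There is an exact sequence
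$$0\to S\to I\xrightarrow{\ \Sigma\ }V/p\to0,\qquad \Sigma(F)=\sum_{v\neq0}F(v)\,v,$$
where $S$ consists of the homogeneous polynomials of degree $p-2$. Indeed, $\Sigma$ is onto, it kills $S$ because a polynomial of degree $p-1$ sums to zero over $\FF_p^2$, and the ranks are $p-1$, $p+1$ and $2$.

The class $\Sigma(y)$ is the transfer of $y\otimes P$. Moreover $w^*(y\otimes P)=\langle\alpha,P\rangle P'=\phi_*\alpha$. Since $Y_1\to Y_0$ has degree $p-1$, we find
$$\Sigma(y)=(p-1)\,T_p\alpha=0 .$$
So $y$ comes from a class $y'\in H^1(Y,S)$. On $Y(p)$ the local system $S$ is constant, and $y|_{Y(p)}$ is obtained from $y'|_{Y(p)}$ by applying a linear form, namely evaluation at $P$.

The Brauer character of $S$ at a regular element with eigenvalues $\zeta^{\pm1}$ is $(\zeta^{p-1}-\zeta^{1-p})/(\zeta-\zeta^{-1})$. It is $0$ in the split case and $-\zeta-\zeta^{-1}$ in the non-split case. At $\pm1$ the Brauer character is $\pm(p-1)$. Since $S$ is absolutely irreducible, it follows that $S$ is the reduction of a $G$-stable lattice $\Theta$ in some $\Theta_\theta$, over the integers $\mathfrak{o}$ of a finite extension of $\QQ_p$.

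As $H^2(Y,\Theta)=0$, the class $y'$ lifts to $H^1(Y,\Theta)$. We restrict this lift to $Y(p)$ and apply a lift of the linear form. The result is a class in $H^1(Y(p),\mathfrak{o})$ that is $\Theta_\theta^\vee$-isotypic and reduces to $y|_{Y(p)}$. It lies in $\Lambda\otimes\mathfrak{o}$, because $\Lambda$ is saturated. Consequently $y|_{Y(p)}$ lies in the subspace $\Lambda/p$ of $H^1(Y(p),\FF_p)$. We let $\lambda\in\Lambda$ be a lift of it.

Finally, a point of $Y_2$ determines $\tilde P$ modulo $p^2V$, hence a vector $Q'=\tilde P/p$ in $V'/p$. The pair $(P',Q')$ is a symplectic basis. This defines a morphism $\psi:Y_2\to Y(p)$ that covers $w$. Thus $\psi^*\lambda\equiv(w^*y)|_{Y_2}=x|_{Y_2}$, and $\lambda\notin p\Lambda$ by Lemma \ref{xnonzero}.
\end{proof}

\subsection{The vanishing of transfers}

Let $\Delta_j\subset(\ZZ/p^j)^*$ be the subgroup of elements congruent to $1$ modulo $p$.

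\begin{lemma}\label{homs}
A morphism of Hodge structures $\Lambda\otimes\QQ\to H^1(\overline{Y}_j,\QQ)$ is zero if $j=1$. Its image is fixed by $\Delta_j$ if $j=2$ or $3$.
\end{lemma}

\begin{proof}
Fix a prime $q\neq p$, and write $\rho_f$ for the $q$-adic representation of a newform $f$ of weight $2$. We use two known results. By Carayol \cite{Ca}, the restriction of $\rho_f$ to a decomposition group at $p$ corresponds to the local component $\pi_{f,p}$; in particular its conductor is the $p$-part of the level of $f$. By Ribet \cite[Section 4]{R1}, either $\rho_f$ is irreducible on every open subgroup, or it is induced from a Hecke character of an imaginary quadratic field.

The space $H^1(\overline{Y}_j,\overline{\QQ}_q)$ is a sum of representations $\rho_{f'}$ with $f'$ of level dividing $\ell p^j$. The diamond operators act on each summand through the character of $f'$.

On an open subgroup of the Galois group, $\Lambda\otimes\overline{\QQ}_q$ is a sum of representations $\rho_f$ such that $\pi_{f,p}$ contains a cuspidal representation of $\GL_2(\FF_p)$ lying over some $\Theta_\theta$. Such a $\pi_{f,p}$ is supercuspidal of depth zero. By the tame local Langlands correspondence \cite{BH}, the restriction of $\rho_f$ at $p$ is irreducible, and it is induced from a tame character of the unramified extension $\QQ_{p^2}$. As $\theta$ is injective, a generator of tame inertia has projective order $p+1$.

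A multiple of our morphism comes from a homomorphism of abelian varieties, which is defined over a number field. So it suffices to consider $f$ and $f'$ as above such that $\rho_f$ and $\rho_{f'}$ have a common constituent on an open subgroup. We claim that the restriction of $\rho_{f'}$ at $p$ is then induced from a character $\chi$ of $\QQ_{p^2}$.

If $f$ has no complex multiplication, then $\rho_{f'}$ is a twist of $\rho_f$, and the claim is clear. Suppose that $f$ has complex multiplication by a field $K$. Then $f'$ also has complex multiplication. The field is the same, since powers of the Frobenius values of the common character generate it. The prime $p$ does not split in $K$, because $\rho_f$ is irreducible at $p$. If $p$ ramified in $K$, a generator of tame inertia would have trace zero in $\rho_f$, hence projective order $2\neq p+1$. So $p$ is inert in $K$, and the claim follows.

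The exponent of $p$ in the level of $f'$ is therefore $2a(\chi)$, where $a(\chi)$ is the conductor exponent of $\chi$. It is not zero, since $\overline Y$ has genus $0$, and it is at most $j\leq3$. Thus $j\geq2$ and $a(\chi)=1$. So $\rho_{f'}$ is tame at $p$, and the character of $f'$ is trivial on $\Delta_j$.
\end{proof}

\begin{proposition}\label{transfer}
Let $Y'\to Y$ be a connected finite \'etale covering, and let $\chi$ be a section of $V/p^k$ over $Y'$. Let $u\in H^1(\overline{Y'},\ZZ)$ be in the image of a morphism of Hodge structures $\Lambda\otimes\QQ\to H^1(\overline{Y'},\QQ)$. Then
$$\tr_{Y'/Y}(u\otimes\chi)=0\quad\text{in } H^1(Y,V/p^k).$$
\end{proposition}

\begin{proof}
We may assume that $\chi$ has order $p^j$ with $1\leq j\leq k$. Then $\chi=p^{k-j}P$ for a morphism $Y'\to Y_j$ over $Y$. Transfers are morphisms of Hodge structures. By the projection formula we may therefore take $Y'=Y_j$, and prove that $\tr(u\otimes P)=0$ in $H^1(Y,V/p^j)$.

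If $j=1$, then $u=0$ by Lemma \ref{homs}. If $j\geq2$, the same lemma shows that $u$ is fixed by $\Delta_j$. Let $\iota$ be the diamond operator $P\mapsto-P$, and put $u^-=u-\iota^*u$, so that $\tr(u^-\otimes P)=2\tr(u\otimes P)$. Consider the exact sequence
$$H^1(Y_j/\Delta_j,\ZZ)\to H^1(Y_j,\ZZ)^{\Delta_j}\to H^2(\Delta_j,\ZZ).$$
The involution $\iota$ commutes with $\Delta_j$, so it acts trivially on the last group. Hence $u^-$ is the pull-back of a class $u'$ on $Y_j/\Delta_j$.

We have $\sum_{a\in\Delta_j}aP=p^{j-1}P$, and this section is already defined on $Y_1$. Two applications of the projection formula give
$$\tr_{Y_j/Y}(u^-\otimes P)=\tr_{Y_1/Y}(u''\otimes p^{j-1}P),$$
where $u''\in H^1(Y_1,\ZZ)$ is the transfer of $u'$. Now $p^{j-1}u''=\tr_{Y_j/Y_1}(u^-)$, which vanishes by Lemma \ref{homs}. Since $H^1(Y_1,\ZZ)$ is torsion free, $u''=0$. As $p$ is odd, this proves the statement.
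\end{proof}

\section{The cycles of codimension $2$}\label{cycles}

With $\lambda$ as in Proposition \ref{raising}, we let $Z$ be the abelian variety whose Hodge structure is, up to Tate twist,
$$H_1(Z,\ZZ)=\Lambda^+:=\Lambda+\ZZ\,\frac{\lambda}{p}.$$
If $X$ is a smooth variety, a cycle $\sigma\in CH^2(Z\times X)$ induces a homomorphism $\sigma_*:\Lambda^+\to H^3(X,\ZZ)$ by slant product. We call such homomorphisms \emph{algebraic}.

\subsection{A stable birational invariant}

For $X$ smooth and projective, let $\mathcal{D}(X)$ be the group of morphisms of Hodge structures $\Lambda^+(-1)\to H^3(X,\ZZ)$, modulo the algebraic ones. The following lemma is standard (\emph{cf.} \cite{CV,V}).

\begin{lemma}\label{invariant}
The group $\mathcal{D}(X)$ is a stable birational invariant. It vanishes if $X$ is retract rational. It is killed by $m$ if there is a dominant rational map $\PP^{\dim X}\dashrightarrow X$ of degree $m$.
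\end{lemma}

\begin{proof}
Blowing up a smooth center $B$ adds a summand $H^1(B,\ZZ)(-1)$ to $H^3$. Taking the product with a projective space adds a summand $H^1(X,\ZZ)(-1)$. Morphisms to these summands are algebraic, by the Lefschetz theorem on $(1,1)$-classes. Weak factorization \cite{AKMW} gives the first claim, and so $\mathcal{D}$ vanishes for rational varieties.

Suppose that $X$ is retract rational. Resolving indeterminacies, we find morphisms $X'\to X''\to X$ of smooth projective varieties, with $X''$ rational, whose composition is birational. The pull-back $\mathcal{D}(X)\to\mathcal{D}(X')$ is injective and factors through $\mathcal{D}(X'')=0$. For the last claim, resolve the map to a morphism $f$ and use $f_*f^*=m$.
\end{proof}

\subsection{The algebraic classes}

\begin{proposition}\label{algebraic}
For every $\sigma\in CH^2(Z\times U)$ and every $\mu\in\Lambda^+$, the class $\sigma_*(\mu)$ is vertical, and $\epsilon(\sigma_*(\mu))=0$.
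\end{proposition}

\begin{proof}
We first find generators of $K_0(Z\times U)$. By homotopy invariance and localization \cite{Th}, this group is generated by classes coming from $\cG$-equivariant coherent sheaves on $Z\times Y$. Such a sheaf splits according to the weights of $\mathbb{G}_m\subset\cG$.

The sheaves of a given weight are the modules over a locally free $\cO_Y$-algebra, whose fibers are twisted group algebras of the groups $A_y$. These fibers are semisimple. So the algebra is an Azumaya algebra over its center, and the center is finite \'etale over $Y$. By Tsen's theorem, on each component $Y'$ of the center the algebra is $\mathcal{E}nd(\cR)$ for a vector bundle $\cR$. This bundle is $\cG$-equivariant, and it defines a vector bundle on $U'=U\times_YY'$, which we also call $\cR$. By Morita equivalence, $K_0(Z\times U)$ is generated by the classes
$$\pi_*(\cN\otimes\cR),$$
where $\pi:Z\times U'\to Z\times U$ is the projection and $\cN$ is a vector bundle on $Z\times Y'$.

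Let $F^\bullet$ be the filtration of $K_0$ by codimension of support. The class $(\cN-\operatorname{rk}\cN)(\cR-\operatorname{rk}\cR)$ lies in $F^2$, with leading term $c_1(\cN)c_1(\cR)$. Expanding this product, we see that every element of $K_0(Z\times U)$ is a sum $\kappa_1+\kappa_2+\kappa_3$ of the following kind. The class $\kappa_1$ is pulled back from $Z\times Y$, and $\kappa_2$ is pulled back from $U$. The class $\kappa_3$ lies in $F^2$, and its leading term is an integral combination of cycles
\begin{equation}\label{generators}
\pi_*\big(c_1(\cN)\cdot c_1(\cR)\big).
\end{equation}
On a smooth variety, $-c_2:F^2/F^3\to CH^2$ is inverse to the natural map \cite[Example 15.3.6]{F}. So every $\sigma$ has the form
$$c_2(\kappa_1+\kappa_2+\kappa_3)=c_2(\kappa_1)+c_2(\kappa_2)+c_1(\kappa_1)c_1(\kappa_2)+c_2(\kappa_3).$$
The first two terms induce the zero map $\Lambda^+\to H^3(U,\ZZ)$, since $H^3(Y,\ZZ)=0$. The third has the form \eqref{generators}, with $Y'=Y$.

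It remains to treat a cycle $\sigma$ of the form \eqref{generators}, where $\cR$ is any vector bundle on $U'$. The line bundle $\det\cN$ extends to $Z\times\overline{Y'}$. So it induces a morphism of Hodge structures $\Lambda^+\to H^1(\overline{Y'},\ZZ)$. If $u$ is the image of $\mu$, then $\sigma_*(\mu)=\pm\tr_{U'/U}(u\cup c_1(\cR))$. This class is vertical, and
$$\epsilon(\sigma_*(\mu))=\pm\tr_{Y'/Y}\big(u\otimes r(c_1(\cR))\big).$$
The right-hand side vanishes by Proposition \ref{transfer}.
\end{proof}

\subsection{A Hodge class that is not algebraic}

Let $X$ be a smooth projective compactification of $U$ such that $U\to Y$ extends to a morphism $X\to\overline{Y}$, and such that $X\setminus U$ is a divisor.

\begin{proposition}\label{hodge}
There is a morphism of Hodge structures $h:\Lambda^+(-1)\to H^3(X,\ZZ)$ with $h(\lambda/p)|_U=\pm\beta b(\alpha)$.
\end{proposition}

\begin{proof}
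Write $b=b(\alpha)$, and let $\partial b\in H^3(X,U;\ZZ/p)$ be its coboundary. Let $D_i$ be the components of $X\setminus U$, and let $D_i^\circ\subset D_i$ be small dense open subsets. The residue map
\begin{equation}\label{residue}
H^3(X,U;\ZZ/p)\to\bigoplus_iH^1(D_i^\circ,\ZZ/p)
\end{equation}
is injective, since a subvariety of codimension $2$ supports no class of degree $3$. We compute the residues of $b$.

Suppose that $D_i$ maps to a point of $\overline{Y}$. By Lemma \ref{alpha}, the class $\alpha$ vanishes over a neighborhood of this point. So the residue of $b$ is zero.

Suppose that $D_i$ dominates $\overline Y$. The residue of $\xi$ is a section $P_i$ of $V/p^k$ over $D_i^\circ$. The residue of $b$ is $\langle\alpha,P_i\rangle$, up to a sign independent of $i$, which we absorb in $b$. It vanishes if $P_i\equiv0\pmod p$. Otherwise, as $k\geq2$, the reduction of $P_i$ modulo $p^2$ defines a morphism $D_i^\circ\to Y_2$, and the residue of $b$ is the pull-back of $x$. In this last case we compose with $\psi$ and resolve. This gives a morphism $f_i:\tilde D_i\to\overline{Y(p)}$ from a desingularization of $D_i$. By Proposition \ref{raising}, the residue of $b$ is $f_i^*\lambda$ modulo $p$.

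Summing the Gysin maps over the indices $i$ of the last kind, we define
$$\gamma:\Lambda\to H^3(X,U;\ZZ),\qquad \gamma(\mu)=\sum_i(\tilde D_i\to X)_*f_i^*\mu .$$
The induced map $\gamma_X:\Lambda(-1)\to H^3(X,\ZZ)$ is a morphism of Hodge structures. Since \eqref{residue} is injective, $\gamma(\lambda)\equiv\partial b\pmod p$.

Represent $\gamma(\lambda)$ by an integral cocycle $z$ on $X$ that vanishes on $U$. The congruence says that $z=\delta B+pc$ for integral cochains $B$ and $c$ on $X$, where $B|_U$ modulo $p$ is a cocycle representing $b$. It follows that $c$ is a cocycle, that $p[c]=\gamma_X(\lambda)$, and that $[c]|_U=-\beta b$. As $\lambda\notin p\Lambda$, we can extend $\gamma_X$ to $\Lambda^+$ by setting $h(\lambda/p)=[c]$.
\end{proof}

\begin{theorem}\label{general}
Under Assumption \ref{assumption}, let $X$ be any smooth projective model of $M(\cL,A)$. Then $\mathcal{D}(X)$ has an element that is not killed by any integer prime to $p$.
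\end{theorem}

\begin{proof}
By Lemma \ref{invariant}, we may replace $X$ by the compactification of $U$ chosen above. Let $h$ be as in Proposition \ref{hodge}. If $mh$ is algebraic, then $m\,\epsilon(\beta b(\alpha))=0$ by Proposition \ref{algebraic}. Lemma \ref{nonzero} shows that $p$ divides $m$.
\end{proof}

\section{The Artin--Mumford invariant}\label{brauer}

\begin{proposition}\label{brauerzero}
Suppose that $\gcd(n,2\ell e)=1$. Then $\Br(X)=0$ for every smooth projective model $X$ of $\cM_{\ell,e,n}$. In particular, $H^3(X,\ZZ)$ is torsion free.
\end{proposition}

\begin{proof}
We take $\cL$ as in Proposition \ref{coarse} and $A=\cE[n]$. The Brauer group is a stable birational invariant, so we may assume that $X$ compactifies $U$. Then $\Br(X)$ injects into
$$\Br(U)=H^2(U,\QQ/\ZZ)\big/\Pic(U)\otimes\QQ/\ZZ .$$
The commutator pairing of $\cG$ is perfect on $A$. So the extension class of $\cG_y$ generates $H^3(A_y,\ZZ)\cong\ZZ/n$, and the spectral sequence of $B\cG_y\to BA_y$ gives $H^3(U_y,\ZZ)=0$. Thus $H^2(U_y,\QQ/\ZZ)=H^2(U_y,\ZZ)\otimes\QQ/\ZZ$. Since $H^2(U_y,\ZZ)$ has rank one, this group equals $c_1(\det\cW)\otimes\QQ/\ZZ$. By \eqref{leray}, every element of $\Br(U)$ is therefore of the form $\langle\alpha\cup\xi\rangle$. Here $\alpha\in H^1(Y,V/n)$ is now arbitrary, and $\xi\in H^1(U,V/n)$ is the class of the $A$-torsor.

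Assume that this element extends to $X$. Let $F$ be the function field of the smallest covering of $Y$ that trivializes $V/n$, and let $P\in V/n$. Choose a lift $\tilde P\in\cG(F)$, and put $a=\tilde P^n\in F^*$. The bundle $\cL^{\otimes\ell}$ is symmetric over $F$. So its theta group has an automorphism that fixes the center and sends the image of $\tilde P$ to a scalar multiple of its inverse. Taking $n$-th powers shows that $a^{2\ell}$ is an $n$-th power, and hence so is $a$. We may thus assume that $\tilde P^n=1$.

Through $\tilde P$, the covering $t^{1/n}$ of $\operatorname{Spec}F((t))$ induces a $\cG$-torsor. By Hilbert's Theorem 90, this torsor comes from an $F((t))$-point of $U$. The value of our Brauer class at this point has residue $\pm\langle\alpha,P\rangle$. The point extends to an $F[[t]]$-point of $X$, so this residue is zero in $H^1(F,\ZZ/n)$.

As $P$ is arbitrary, $\alpha$ comes from $H^1(\SL_2(\ZZ/n),(\ZZ/n)^2)$. This group vanishes because $n$ is odd. Hence $\Br(X)=0$. The torsion subgroup of $H^3(X,\ZZ)$ is a quotient of $\Br(X)$.
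\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{coarse}, the variety $X$ is birational to $M(\cL,\cE[n])$ with $d=en$, so it is unirational. Assumption \ref{assumption} holds because $p\nmid e$. Part (1) follows from Theorem \ref{general} and Lemma \ref{invariant}.

A morphism $h$ that is non-zero in $\mathcal{D}(X)$ is an integral Hodge class in $H^1(Z,\ZZ)\otimes H^3(X,\ZZ)$ that is not algebraic. This proves (2).

Under the hypothesis of (3), Proposition \ref{brauerzero} shows that $\Br(X)=0$ and that $H^3(X,\ZZ)$ is torsion free. So $h$ is given by a homomorphism from $Z$ to the intermediate Jacobian $J^3(X)$. A universal cycle is a cycle of codimension $2$ on $J^3(X)\times X$ whose Abel--Jacobi map is the identity \cite{V}. If one existed, its pull-back to $Z\times X$ would induce $h$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{strata}]
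Let $p$ run over the odd primes that are inert in $K_7$, and let $X_p$ be a smooth projective model of $\cM_{7,2,p^2}$. Its Brauer group is trivial. The map $\PP(\cW)\dashrightarrow X_p$ has degree $p^4$. By Lemma \ref{invariant} and Theorem \ref{general}, the group $\mathcal{D}(X_p)$ formed with the abelian variety $Z$ attached to $p$ is not killed by any integer prime to $p$. For the same $Z$ and $p'\neq p$, the group $\mathcal{D}(X_{p'})$ is killed by $p'^4$. So $X_p$ and $X_{p'}$ are not stably birational.

For the second statement, we apply Theorem \ref{general} and Lemma \ref{invariant} to the variety of Proposition \ref{coarse}(2), with $\ell=e=7$ and $n=p^2$. The genus is $147p^2+1$, which equals $1324$ for $p=3$.
\end{proof}

\end{document}
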